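\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\ch}{\mathsf{CH}}
\newcommand{\gch}{\mathsf{GCH}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\oca}{\mathsf{OCA}}
\newcommand{\ps}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\st}{\trianglelefteq}
\newcommand{\res}{{\restriction}}
\newcommand{\seq}{\subseteq}
\newcommand{\es}{\emptyset}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{assumption}[definition]{Assumption}

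\begin{document}

\title{Open Colorings and Homogeneous Sets of Size $\aleph_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is consistent, relative to $\zfc$, that $2^{\aleph_0}=\aleph_3$ and every open graph on a separable metric space either has a clique of size $\aleph_2$ or is covered by $\aleph_1$ independent sets. In particular, every open coloring of a set of $\aleph_2$ reals has a homogeneous set of size $\aleph_2$. This answers a question of Shelah. Following Gilton and Neeman, we use a forcing with restricted memory, assembled from names which behave well when interpreted by several overlapping copies of a small poset. Our symmetric names are names for single vertices. They allow us to approximate a c.c.c.\ poset of size $\aleph_3$ by countable pieces without collapsing $\aleph_2$.
\end{abstract}

\maketitle

\section{Introduction}

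Sierpi\'nski's coloring shows that Ramsey's Theorem fails for every uncountable set of reals. It compares the usual order with a well-order, and so it pays no attention to the topology. For colorings which do respect the topology, there is a rich Ramsey theory at $\aleph_1$. This paper concerns the next cardinal.

\begin{definition}
An \emph{open graph} on a separable metric space $X$ is a symmetric, irreflexive relation which is open in $X\times X$. A subset of $X$ is a \emph{clique} if any two of its points are related, and \emph{independent} if no two are. It is \emph{homogeneous} if it is a clique or independent.
\end{definition}

Building on \cite{Baumgartner} and \cite{AS}, Abraham, Rubin, and Shelah \cite{ARS} proved it consistent that every open graph on an uncountable space has an uncountable homogeneous set. They also introduced the axiom $\oca_{ARS}$, by which a clopen graph of size $\aleph_1$ is covered by countably many homogeneous sets. Todor\v{c}evi\'c's axiom $\oca_T$ \cite{Todorcevic} says that every open graph has an uncountable clique or is covered by countably many independent sets.

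In \cite[\S2]{Shelah666}, Shelah asked whether the first statement below is consistent. He also asked about a version of Todor\v{c}evi\'c's axiom at $\aleph_2$. The second statement is obtained from $\oca_T$ by raising both of its cardinals.

\begin{definition}
$\oca'_{\aleph_2}$ states that $2^{\aleph_0}\geq\aleph_2$ and that every open graph on a subset of $2^\om$ of size $\aleph_2$ has a homogeneous set of size $\aleph_2$.

$\oca^{\aleph_2}_T$ states that every open graph on a separable metric space, of any size, has a clique of size $\aleph_2$ or is covered by $\aleph_1$ independent sets.
\end{definition}

If $2^{\aleph_0}\geq\aleph_2$, the second statement implies the first. Three classical facts limit what one can hope for. First, $\oca'_{\aleph_2}$ makes every real function monotone on a set of size $\aleph_2$, so by the theorem of Sierpi\'nski and Zygmund \cite{SZ} it requires $2^{\aleph_0}\geq\aleph_3$. Second, there is an open graph of size $\mathfrak b$ with no homogeneous set of size $\mathfrak b$, and $\oca_T$ implies $\mathfrak b=\aleph_2$ (see \cite{Todorcevic}). Thus $\oca'_{\aleph_2}$ fails in every model of $\oca_T$, whatever the size of the continuum. Third, $\oca_{ARS}$ is false for spaces of size $\aleph_2$. Indeed, there is a clopen graph on $2^\om\times2^\om$ whose homogeneous sets are functions or inverses of functions (see \cite{GKKS}), and countably many such sets cannot cover $Y\times Y$ when $|Y|=\aleph_2$ (see \cite{Sierpinski}).

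Several constructions give open coloring axioms with a large continuum. Gilton and Neeman \cite{GN} obtained $\oca_{ARS}$ with $2^{\aleph_0}=\aleph_3$. Farah obtained $\oca_T$ for spaces of size $\aleph_1$ with the continuum arbitrarily large (see \cite{GN}, and also \cite{AG}). The homogeneous sets in these results have size $\aleph_1$. Shelah \cite{ShelahSquare} has obtained square bracket relations below the continuum, such as $\aleph_5\to[\aleph_2]^2_{n,2}$, in which the set found is smaller than the set colored. The closest work on our problem concerns Baumgartner's Axiom for $\aleph_2$-dense sets. Moore and Todor\v{c}evi\'c \cite{MT} showed how to force that axiom from a combinatorial principle $(**)$, and Krueger \cite{Krueger} split $(**)$ into two statements, each consistent with the $\ch$. We do not use these principles.

The main difficulty is the chain condition. To add an uncountable clique under the $\ch$, Todor\v{c}evi\'c chooses $\aleph_1$ vertices, each outside all closed independent sets seen so far, and forces with the finite cliques among them. One cardinal higher, this argument gives only the $\aleph_2$-c.c., which does not protect $\om_1$. We overcome this difficulty and prove the following.

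\begin{theorem}\label{thm:main}
If $\zfc$ is consistent, then so is $\zfc+\oca_T^{\aleph_2}+2^{\aleph_0}=\aleph_3$. In particular, $\oca'_{\aleph_2}$ is consistent.
\end{theorem}

Being strictly increasing is an open relation on pairs of points in the plane, and being incomparable under inclusion is an open relation on $\mathcal P(\om)$. So we also obtain the following.

\begin{corollary}
It is consistent with $2^{\aleph_0}=\aleph_3$ that every real function on a set of $\aleph_2$ reals is monotone on a set of size $\aleph_2$, and that every family of $\aleph_2$ subsets of $\om$ includes a chain or an antichain of size $\aleph_2$.
\end{corollary}

The idea which we take from \cite{GN} is that of a symmetric name. Gilton and Neeman construct a single name for a preassignment of colors which works for all the copies of a small poset inside a large restricted memory iteration, under all permitted overlaps between the copies. They use the $\ch$ to count the possible counterexamples up to isomorphism, and they graft copies of these counterexamples onto the forcing. We apply the same plan to names for vertices. By counting and grafting, we show that the vertices which have no symmetric name over a given set of size $\aleph_1$ are covered by $\aleph_1$ independent sets. Given enough symmetric names, we can add a clique of size $\aleph_2$.

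Other ingredients also have precedents. Restricted memory goes back to Shelah \cite{ShelahNull}. Our vertices are chosen along a chain, as in \cite{Todorcevic}. We first force with countable conditions and then with finite ones, as in Baumgartner's thinning of almost disjoint families \cite{BaumgartnerAD}. The language of strong extensions and free amalgams comes from model theory (see \cite{Hrushovski}).

In Section 2 we introduce \emph{frames}, which describe countable posets with restricted memory, and strong extensions of frames. Section 3 treats symmetric names. In Section 4 we define a poset of frames and show that it preserves cardinals. In Section 5 we show that the generic frame gives a c.c.c.\ poset, and we find the symmetric names. Section 6 carries out the construction in $L$. No familiarity with \cite{GN} is needed.

\section{Frames}

\subsection{Notation and Conventions}

It is convenient to work with one fixed graph. For $a,b\seq\om\times2$, write $a\sim b$ if there is $(n,i)\in a$ with $(n,1-i)\in b$. This relation is witnessed by finite subsets of $a$ and $b$, and it persists when $a$ and $b$ are enlarged. A family $\cX\seq\mathcal P(\om\times2)$ is \emph{loopless} if $a\not\sim a$ for all $a\in\cX$. It is \emph{independent} if $a\not\sim b$ for all $a,b\in\cX$, and a \emph{clique} if $a\sim b$ for all distinct $a,b\in\cX$.

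\begin{lemma}\label{lem:universal}
Suppose that every loopless family includes a clique of size $\aleph_2$ or is a union of $\aleph_1$ independent families. Then $\oca_T^{\aleph_2}$ holds.
\end{lemma}
\begin{proof}
Write a given open graph on $X$ as $\bigcup_n O_n^0\times O_n^1$. For $y\in X$ let $a_y=\{(n,i):y\in O^i_n\}$. Then $y$ and $z$ are related iff $a_y\sim a_z$. Apply the hypothesis to $\{a_y:y\in X\}$.
\end{proof}

A \emph{name} is a pair $x=(p_x,\nu_x)$, where $p_x$ is a finite set and $\nu_x$ is a countable set of pairs $(w,z)$ with $w$ finite and $z\in\om\times2$. The \emph{support} of $x$ is the union of $p_x$ and these sets $w$. For any set $q$, let
\[
x[q]=\{z:(w,z)\in\nu_x\text{ for some }w\seq q\}.
\]
One should think of $\nu_x$ as a nice name for a vertex, and of $p_x$ as a condition which forces that the vertex lies in the space of interest. Ordinary forcing names will carry a dot.

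\subsection{Definition and Basic Facts}

\begin{definition}
A \emph{frame} is a set, divided into \emph{coordinates} and \emph{candidates}, with the following data:
\begin{enumerate}
\item a \emph{rank} below $\om_1$ for each coordinate;
\item a strict partial order $\prec$ on the coordinates, such that $u\prec v$ implies that $u$ has smaller rank than $v$;
\item for each candidate $e$, a coordinate $c(e)$ and a name $x_e$ whose support consists of candidates $f$ with $c(f)\prec c(e)$.
\end{enumerate}
The rank of $e$ is that of $c(e)$. We write $p_e$ for $p_{x_e}$ and $e[q]$ for $x_e[q]$.

A set $q$ \emph{admits} a set $t$ of candidates if $p_e\seq q$ for all $e\in t$, and $e[q]\sim f[q]$ for all distinct $e,f\in t$ with $c(e)=c(f)$. For a frame $A$, the poset $\ps(A)$ consists of the finite sets of candidates which admit themselves, ordered by reverse inclusion.
\end{definition}

Thus each coordinate adds a clique among its candidates, and $\prec$ records the memory of the coordinate. \emph{All frames are countable}, except for the generic frame $W$ of Section 5.

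A \emph{subframe} of $B$ is a subset $A$, with the inherited data, which contains $c(e)$ and the support of $x_e$ for each candidate $e\in A$. A name is \emph{over} $A$ if its support consists of candidates of $A$. If $q\in\ps(B)$, then $q\cap A\in\ps(A)$, and $x[q]=x[q\cap A]$ for names $x$ over $A$. We never assume that $\ps(A)$ is a complete subposet of $\ps(B)$. An \emph{$A$-exit} is a candidate $e\notin A$ with $c(e)\in A$.

A subframe $A$ of $B$ is \emph{initial} if its coordinates are downward closed in $B$ and $B$ contains no $A$-exits. Each downward closed set of coordinates determines an initial subframe. We write $B_\al$ for the one determined by the coordinates of rank below $\al$. The \emph{height} of $B$ is the least $\al$ with $B=B_\al$.

A \emph{copy of $B$ over $A$} is the image of $B$ under an isomorphism which is the identity on $A$. If $A=B\cap D$ is a subframe of both $B$ and $D$, the \emph{free amalgam} $B\oplus_AD$ is the frame on $B\cup D$ whose order is the transitive closure of the two given orders. A chain can pass from one side to the other only through $A$, so $B$ and $D$ are subframes of the amalgam. When we form an amalgam of frames which meet outside $A$, we first replace one of them by a copy over $A$. The following facts are immediate.
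\begin{enumerate}
\item[(F1)] If $A\seq B$ are subframes of $E$, then $E\oplus_B(B\oplus_AD)=E\oplus_AD$.
\item[(F2)] If $Y$ is initial in $B\oplus_AD$, then $Y=(B\cap Y)\oplus_{A\cap Y}(D\cap Y)$.
\item[(F3)] If $A$ is initial in $B$, then $D$ is initial in $B\oplus_AD$.
\end{enumerate}

\subsection{Strong Extensions}

We want to extend a frame only in such a way that two copies of any new condition, taken over the old frame, can be made compatible. The next definition says what compatibility amounts to.

\begin{definition}
Let $D$ be a subframe of $C^0$ and of $C^1$, and let $r^i\in\ps(C^i)$ for $i<2$. We call $(r^0,r^1)$ a \emph{$D$-pair} if $r^0\cap D=r^1\cap D$, and $e[r^0]\sim f[r^1]$ whenever $e\in r^0$ and $f\in r^1$ are $D$-exits with the same coordinate. The case $e=f$ is included.
\end{definition}

This property is unaffected if we replace $C^1$ by a copy over $D$. If $C^0\cap C^1=D$, it implies that $r^0\cup r^1\in\ps(C^0\oplus_DC^1)$.

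Our requirement must survive later extensions, which are subject to the same requirement. The ranks keep this from being circular.

\begin{definition}\label{def:strong}
We define $A\st B$, read ``$B$ is a \emph{strong extension} of $A$,'' for subframes $A$ of $B$, by recursion on the height of $B$. A \emph{test} for $(A,B)$ is a tuple $(t,\al,D,C,q)$ such that:
\begin{enumerate}
\item $t$ is a nonempty finite set of $A$-exits in $B$, all of rank $\al$;
\item $D$ and $C$ have height at most $\al$, $A_\al\st D$, and $B_\al\oplus_{A_\al}D\st C$;
\item $q\in\ps(C)$ admits $t$.
\end{enumerate}
We set $A\st B$ if for every test there are strong extensions $C^0,C^1$ of $C$, of height at most $\al$, and a $D$-pair $(r^0,r^1)$ with $q\seq r^i\in\ps(C^i)$, such that $e[r^0]\sim e[r^1]$ for all $e\in t$.
\end{definition}

By (1), $\al$ is less than the height of $B$, so the recursion is legitimate. The relation $\st$ is invariant under isomorphism, and $A\st B$ implies $A_\al\st B_\al$ for all $\al$. If $B$ contains no $A$-exits, then $A\st B$. This applies to all initial subframes, including $\es$ and $B$.

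\begin{definition}\label{def:splits}
Let $D$ be a subframe of $C$, let $q\in\ps(C)$, and let $t$ be a finite set of names over $C$. We say that $(q,t)$ \emph{splits over $D$ in $C$} if there are strong extensions $C^0,C^1$ of $C$ and a $D$-pair $(r^0,r^1)$ with $q\seq r^i\in\ps(C^i)$, such that $x[r^0]\sim x[r^1]$ for all $x\in t$. In this context a set of candidates stands for the set of their names.
\end{definition}

\begin{remark}\label{rem:splits}
If $C$ has height at most $\al$, we may replace $C^i$ and $r^i$ by $C^i_\al$ and $r^i\cap C^i_\al$. So the conclusion of Definition \ref{def:strong} says exactly that $(q,t)$ splits over $D$ in $C$.

To verify splitting, it is enough to find witnesses in which $C^1$ strongly extends a copy $\pi(C)$ of $C$ over $D$, with $\pi(q)\seq r^1$ and $x[r^0]\sim\pi(x)[r^1]$ for $x\in t$. We can then transport $C^1$ and $r^1$ by an isomorphism extending $\pi^{-1}$.
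\end{remark}

\begin{proposition}\label{prop:basic}
\leavevmode
\begin{enumerate}
\item[(a)] If $A\st B$ and $A\st E$, then $B\oplus_AE$ strongly extends both $B$ and $E$.
\item[(b)] If $A\st B$ and $q\in\ps(B)$, then $(q,\es)$ splits over $A$ in $B$.
\item[(c)] If $A\st B\st E$, then $A\st E$.
\item[(d)] Let $D$ be a subframe of $D'$, let $D'\st C$, and suppose that $(q,t')$ splits over $D'$ in $C$. Let $t$ be a finite set of names over $D'$. Suppose that $(r,t)$ splits over $D$ in $C^*$ whenever $C^*$ is a strong extension of $C$ of the same height and $q\seq r\in\ps(C^*)$. Then $(q,t\cup t')$ splits over $D$ in $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove the four statements, in order, for frames of height at most $\be$, assuming all four for smaller heights.

(a) Let $(t,\al,D,C,q)$ be a test for $(E,B\oplus_AE)$. The members of $t$ are $A$-exits in $B$. We have $A_\al\st E_\al\st D$, so $A_\al\st D$ by induction. By (F1) and (F2),
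\[
(B\oplus_AE)_\al\oplus_{E_\al}D=B_\al\oplus_{A_\al}D.
\]
Thus we have a test for $(A,B)$, and $(q,t)$ splits over $D$ in $C$. The case of $B$ is symmetric.

(b) If $q$ contains no $A$-exit, then $(q,q)$ is an $A$-pair. Otherwise let $\al$ be the largest rank of an $A$-exit in $q$, and let $t$ be the set of those of rank $\al$. Then $(t,\al,A_\al,B_\al,q\cap B_\al)$ is a test. Let $C^i,r^i$ be witnesses for it. By (a), $B\st B\oplus_{B_\al}C^i$, and $q\cup r^i$ is a condition of this amalgam. Its $A$-exits are the $A_\al$-exits in $r^i$ and the members of $t$. Since $q$ admits $t$, and $e[r^0]\sim e[r^1]$ for $e\in t$, these two conditions form an $A$-pair.

(c) Let $(t,\al,D,C,q)$ be a test for $(A,E)$, and let $D'=B_\al\oplus_{A_\al}D$. By induction, $B_\al\st D'$ and
\[
D\st D'\st E_\al\oplus_{B_\al}D'=E_\al\oplus_{A_\al}D\st C.
\]
Since $B\st E$, the pair $(q,t\setminus B)$ splits over $D'$ in $C$. Suppose that $C^*$ is a strong extension of $C$ of the same height, and $q\seq r\in\ps(C^*)$. Then $D'\st C^*$, and since $A\st B$, the pair $(r,t\cap B)$ splits over $D$ in $C^*$. If $t\setminus B$ or $t\cap B$ is empty, the corresponding assertion follows instead from (b). Now apply (d), which holds for $C$ by induction.

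(d) Take witnesses for the splitting of $(q,t')$, of the same height as $C$. Move the second by an isomorphism $\pi$ over $D'$, so that it meets the first in $D'$. We obtain $C\st C^0$, $\pi(C)\st C^1$, and a $D'$-pair $(r^0,r^1)$ with $q\seq r^0$, $\pi(q)\seq r^1$, and $x[r^0]\sim\pi(x)[r^1]$ for $x\in t'$. Let $C^*=C^0\oplus_{D'}C^1$. By (a) and (c),
\begin{equation}\label{eq:double}
C\st C^*,\qquad\pi(C)\st C^*,\qquad r^0\cap r^1\seq D',\qquad r^0\cup r^1\in\ps(C^*).
\end{equation}
Let $K^i,s^i$ witness that $(r^0\cup r^1,t)$ splits over $D$ in $C^*$. Then $C\st K^0$ and $\pi(C)\st K^1$. We have $x[s^0]\sim\pi(x)[s^1]$ for $x\in t'$ because $r^i\seq s^i$, and for $x\in t$ because $\pi(x)=x$. Remark \ref{rem:splits} finishes the proof.
\end{proof}

From now on we use (a), (c), and (F1) without comment.

\begin{lemma}\label{lem:more}
\leavevmode
\begin{enumerate}
\item[(a)] If a frame $A$ is the union of a $\st$-increasing sequence $\langle A^\xi:\xi<\gamma\rangle$, then $A^\xi\st A$ for all $\xi$.
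\item[(b)] If $E\st A$, $R\st A$, and $E\seq R$, then $E\st R$.
\item[(c)] If $A\st B$ and $Y$ is initial in $B$, then $A\cap Y\st Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each part is proved by induction on the height of the largest frame. In each part, fix a test $(t,\al,D,C,q)$ for the pair in the conclusion.

(a) Choose $\eta\geq\xi$ with $t\seq A^\eta$, and let $D'=A^\eta_\al\oplus_{A^\xi_\al}D$. Then $A^\eta_\al\st D'$, and $A^\eta_\al\st A_\al$ by induction. Hence $D'\st A_\al\oplus_{A^\eta_\al}D'\st C$. So we have a test for $(A^\xi,A^\eta)$.

(b) Let $D'=R_\al\oplus_{E_\al}D$, so that $D'\st C$. By induction $E_\al\st R_\al$, and so $R_\al\st D'$. Hence $D'\st D''$, where $D''=A_\al\oplus_{R_\al}D'=A_\al\oplus_{E_\al}D$. The frame $C^+=D''\oplus_{D'}C$ strongly extends both $D''$ and $C$. Since $E\st A$, the pair $(q,t)$ splits over $D$ in $C^+$, and therefore in $C$.

(c) Write $Z=(A\cap Y)_\al$, which is initial in $A_\al$, and let
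\[
D^+=A_\al\oplus_ZD,\qquad D'=Y_\al\oplus_ZD,\qquad D''=B_\al\oplus_ZD.
\]
Then $A_\al\st D^+$, $D'\st C$, and $D''=B_\al\oplus_{A_\al}D^+=B_\al\oplus_{Y_\al}D'$. By (F3), $D'$ is initial in $D''$. Let $C^+=D''\oplus_{D'}C$. Then $D''\st C^+$, and $C$ is initial in $C^+$.

Thus $(t,\al,D^+,C^+,q)$ is a test for $(A,B)$. Let $C^i,r^i$ be witnesses for it, and let $Y^i$ be the least initial subframe of $C^i$ which includes $C$. Then $Y^i\cap C^+=C$, so $C\st Y^i$ by induction. Also $D^+\cap Y^i=D$. Hence the frames $Y^i$ and the conditions $r^i\cap Y^i$ witness that $(q,t)$ splits over $D$ in $C$.
\end{proof}

We close the section with a criterion which does not mention ranks.

\begin{lemma}\label{lem:criterion}
Let $R$ be a subframe of $A$. Suppose that $(q,\es)$ splits over $D$ in $C$ whenever $R\st D$, $A\oplus_RD\st C$, and $q\in\ps(C)$. Then $R\st A$.
\end{lemma}
\begin{proof}
Given a test $(t,\al,D,C,q)$ for $(R,A)$, let
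\[
D^+=R\oplus_{R_\al}D,\qquad D'=A_\al\oplus_{R_\al}D,\qquad D''=A\oplus_RD^+=A\oplus_{A_\al}D'.
\]
Then $R\st D^+$, $D'\st C$, and $D'$ is initial in $D''$. So $C^+=D''\oplus_{D'}C$ strongly extends $D''$. As $q$ admits $t$, we have $q\cup t\in\ps(C^+)$. Let $C^i,r^i$ witness that $(q\cup t,\es)$ splits over $D^+$ in $C^+$. Each $e\in t$ is a $D^+$-exit in both $r^0$ and $r^1$, so $e[r^0]\sim e[r^1]$. Since $C^+_\al=C$ and $D^+_\al=D$, the frames $C^i_\al$ and the conditions $r^i\cap C^i_\al$ are witnesses for the test.
\end{proof}

\section{Symmetric Names}

In this section we isolate the property which a name needs in order to become a candidate at a new coordinate. Informally, two copies of the name over $R$ can always be made adjacent. This must remain possible after any strong extension $D$ of $R$ has been grafted on and shared by the two copies.

\begin{definition}
Let $R$ be a subframe of $A$. A finite set $t$ of names over $A$ is \emph{symmetric over $R$ in $A$} if $(q,t)$ splits over $D$ in $C$ whenever $R\st D$, $A\oplus_RD\st C$, and $q\in\ps(C)$ includes $p_x$ for every $x\in t$. A name $x$ is symmetric if $\{x\}$ is.
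\end{definition}

By Proposition \ref{prop:basic}(b), if $R\st A$ then the empty set is symmetric over $R$ in $A$.

\begin{lemma}\label{lem:stack}
Suppose that $R\st R'\st A$, that $t$ is a set of names over $R'$ which is symmetric over $R$ in $A$, and that $t'$ is symmetric over $R'$ in $A$. Then $t\cup t'$ is symmetric over $R$ in $A$.
\end{lemma}
\begin{proof}
Given $D$, $C$, and $q$, let $D'=R'\oplus_RD$. Then $R'\st D'$ and $D'\st A\oplus_{R'}D'=A\oplus_RD\st C$. The symmetry of $t'$ and of $t$ gives the two splitting hypotheses of Proposition \ref{prop:basic}(d).
\end{proof}

We will construct coordinates in an order which has nothing to do with their ranks. The next lemma lets us verify strong extensions in the order of construction. It is here that the restriction on memory matters.

\begin{lemma}\label{lem:peel}
Let $R$ be a subframe of $A$. Suppose that for every finite set $a$ of $R$-exits in $A$, there is an initial subframe $Y$ of $A$ such that $\{x_e:e\in a\setminus Y\}$ is a set of names over $Y$ which is symmetric over $R\cap Y$ in $Y$. Then $R\st A$.
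\end{lemma}
\begin{proof}
We use Lemma \ref{lem:criterion}. Let $R\st D$, let $D'=A\oplus_RD\st C$, and let $q\in\ps(C)$. By Proposition \ref{prop:basic}(b), $(q,\es)$ splits over $D'$ in $C$. As in the proof of Proposition \ref{prop:basic}(d), we obtain a copy $\pi(C)$ over $D'$, a frame $C^*$, and a $D'$-pair $(r^0,r^1)$ which satisfy \eqref{eq:double}, with $q\seq r^0$ and $\pi(q)\seq r^1$. Let $r=r^0\cup r^1$. Let $a$ be the set of $R$-exits in $r\cap A$, and take $Y$ as in the hypothesis.

Let $C^-$ be the initial subframe of $C^*$ determined by the coordinates which are not equal to or above any coordinate of $A\setminus Y$. Since $Y$ is initial in $A$, we have $C^-\cap A=Y$. Let $D^-=D\cap C^-$. By Lemma \ref{lem:more}(c) and (F2),
\[
R\cap Y\st D^-\qquad\text{and}\qquad Y\oplus_{R\cap Y}D^-=D'\cap C^-\st C^-.
\]
Moreover, $p_e\seq r\cap C^-$ for $e\in a\setminus Y$. By symmetry, $(r\cap C^-,a\setminus Y)$ splits over $D^-$ in $C^-$. Take witnesses $K^i,s^i$ with $K^i\cap C^*=C^-$. The frame $C^*\oplus_{C^-}K^i$ strongly extends $C^*$, and $s^i\cup r^i$ is one of its conditions. By Remark \ref{rem:splits}, it suffices to show that $(s^0\cup r^0,s^1\cup r^1)$ is a $D$-pair.

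The trace of $s^i\cup r^i$ on $D$ is $(s^i\cap D^-)\cup(r^i\cap D)$, which does not depend on $i$. Let $e\in s^0\cup r^0$ and $f\in s^1\cup r^1$ be $D$-exits with the same coordinate. If this coordinate is in $D^-$, then $e\in s^0$ and $f\in s^1$, and so $e[s^0]\sim f[s^1]$. Otherwise $e\in r^0$ and $f\in r^1$, and there are three cases.

If neither $e$ nor $f$ is in $D'$, then both are $D'$-exits, so $e[r^0]\sim f[r^1]$.

If $e\neq f$ and one of them, say $e$, is in $D'$, then $e\in r^1$. Since $r^0\cap D'=r^1\cap D'$, we have $e[r^0]=e[r^1]\sim f[r^1]$.

Finally, if $e=f\in D'$, then $e\in A\setminus R$ and $c(e)\in A\cap D=R$. Thus $e\in a\setminus Y$, and $e[s^0]\sim e[s^1]$.
\end{proof}

\section{Forcing with Frames}

Assume the $\gch$ from now on. We describe a recursion of length $\om_3$ which produces a poset $\bS$ of frames. The results of this section hold regardless of the choices made during the recursion. We will make these choices in Section 6.

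\subsection{The Poset}

At stage $\tau<\om_3$ we create a \emph{block}, which is a subset of $\{\tau\}\times\om_2$. For $\tau\leq\om_3$, let $U_\tau$ be the union of the earlier blocks, and let $U=U_{\om_3}$. Each element of a block is declared to be either a coordinate, with a fixed rank, or a candidate, with a fixed coordinate and name. We also define a set $\bS_\tau$ of frames contained in $U_\tau$. These frames use the declared data, but each has its own order $\prec$. We write $A\res\si$ for $A\cap U_\si$.

Let $\bS_0=\{\es\}$. For limit $\tau$, let $\bS_\tau$ consist of the frames $A\seq U_\tau$ such that $A\res\si\in\bS_\si$ for all $\si<\tau$. Each stage $\tau$ is of one of the following two kinds.

\medskip
\noindent\textbf{Grafting stages.} We choose $E\in\bS_\tau$ and a strong extension $F$ of $E$ with $F\setminus E\seq\{\tau\}\times\om_2$. The block is $F\setminus E$, with the data from $F$, and
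\[
\bS_{\tau+1}=\bS_\tau\cup\{A\oplus_EF:A\in\bS_\tau\text{ and }E\st A\}.
\]
The stage is \emph{trivial} if $E=F=\es$.

\medskip
\noindent\textbf{Clique stages.} We choose $\be<\om_1$ and a sequence $\langle M^i,E^i,x^i:i<\om_2\rangle$ such that:
\begin{enumerate}
\item[(C1)] the sets $M^i$ are closed, in the sense defined below, and increase to $U_\tau$;
\item[(C2)] $E^i\in\bS_\tau$ has height at most $\be$, $E^i\seq M^{i+1}$, and $x^i$ is a name over $E^i$;
\item[(C3)] whenever $E^i\st A\in\bS_\tau$, the name $x^i$ is symmetric over $A\cap M^i$ in $A$.
\end{enumerate}
The block consists of a coordinate $v_\tau$ of rank $\be$ and candidates $e^i$, for $i<\om_2$, with coordinate $v_\tau$ and name $x^i$. To obtain $\bS_{\tau+1}$, we add to $\bS_\tau$ all frames $A\seq U_{\tau+1}$ such that $A\res\tau\in\bS_\tau$, $v_\tau$ is a $\prec$-maximal coordinate of $A$, and $E^i\st A\res\tau$ whenever $e^i\in A$.

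\begin{definition}
A set $M\seq U_\tau$ is \emph{closed} if $|M|\leq\aleph_1$ and the following hold at each stage $\si<\tau$, in the notation of that stage:
\begin{enumerate}
\item at a grafting stage, if $M$ meets $F\setminus E$, then $F\seq M$;
\item at a clique stage, if $e^i\in M$, then $E^i\cup\{v_\si\}\seq M$;
\item at a clique stage, if $v_\si\in M$ and $e^i\notin M$, then $M\cap U_\si\seq M^i$.
\end{enumerate}
\end{definition}

This notion does not depend on $\tau$, as long as $M\seq U_\tau$. By (1) and (2), $A\cap M$ is a subframe of $A$ for each $A\in\bS_\tau$.

Let $\bS=\bS_{\om_3}$, where $B$ is a stronger condition than $A$ if $A\st B$. Note that $\bS_\tau=\{A\in\bS:A\seq U_\tau\}$.

\begin{lemma}\label{lem:closure}
Every subset of $U_\tau$ of size at most $\aleph_1$ is contained in a closed subset of $U_\tau$.
\end{lemma}
\begin{proof}
Enlarge the set in $\om$ steps. Given the current set $N$, add what (1) and (2) require. Also, for each $v_\si\in N$, use (C1) at stage $\si$ to find $j<\om_2$ with $N\cap U_\si\seq M^j$, and add the candidates $e^i$ of that stage for all $i<j$. If $v_\si$ is eventually added and $e^i$ never is, then at every step $N\cap U_\si\seq M^i$. So the union is closed.
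\end{proof}

\begin{lemma}\label{lem:S}
\leavevmode
\begin{enumerate}
\item[(a)] If $A\in\bS$, then $A\res\si\st A$. If $A\st B$ are in $\bS$, then $A\res\si\st B\res\si$.
\item[(b)] If $A^0\st A^1\st\cdots$ are in $\bS$, then their union is in $\bS$ and strongly extends each $A^n$. Thus $\bS$ is countably closed.
\item[(c)] Suppose that $A,B,R\in\bS$, $A\cap B=R$, $R\st A$, and $R\st B$. Then $A\oplus_RB\in\bS$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $A\res\si\st A\res(\si+1)$. At grafting stages this follows from Proposition \ref{prop:basic}(a), and at clique stages the smaller frame is initial in the larger. Lemma \ref{lem:more}(a) handles limits. The second assertion follows from the first by Lemma \ref{lem:more}(b).

(b) Let $A$ be the union. By (a) and Lemma \ref{lem:more}(a), $A^n\res\si\st A\res\si$ for all $n$ and $\si$. So a requirement $E\st A^n\res\si$ or $E^i\st A^n\res\si$ passes to $A\res\si$. The requirements on the order are preserved by increasing unions. By induction on $\si$, it follows that $A\res\si\in\bS_\si$.

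(c) Let $K^\si=(A\res\si)\oplus_{R\res\si}(B\res\si)$. By (a), this frame strongly extends $A\res\si$ and $B\res\si$. We show by induction that $K^\si\in\bS_\si$ and that it has the earlier $K^\rho$ as subframes. At limits we take unions, and nothing changes at a stage whose block misses $A\cup B$. At any other grafting stage, $E\st K^\si$, and the order of $K^{\si+1}$ is generated by those of $K^\si$ and $F$. So $K^{\si+1}=K^\si\oplus_EF$. At any other clique stage, $v_\si$ is maximal on each side which contains it. So it is maximal in $K^{\si+1}$, and $K^{\si+1}\res\si=K^\si$. Finally, $E^i\st K^\si$ for each $e^i\in A\cup B$.
\end{proof}

\subsection{The Chain Condition}

The following proposition is the purpose of the symmetry requirement (C3).

\begin{proposition}\label{prop:root}
If $A\in\bS$ and $M$ is closed, then $A\cap M\in\bS$ and $A\cap M\st A$.
\end{proposition}
\begin{proof}
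We prove this for $A\in\bS_\tau$ and all closed $M$, by induction on $\tau$. Let $R=A\cap M$. In the two successor cases we assume that $A\in\bS_{\tau+1}\setminus\bS_\tau$, and we write $A'=A\res\tau$ and $R'=R\res\tau$. By induction, $R'\in\bS_\tau$ and $R'\st A'$. If $M$ misses the block at $\tau$, then $R=R'\st A'\st A$. So we may assume that $M$ meets the block.

\medskip
\noindent\textbf{Case 1:} $A\in\bS_{\tau+1}$ and $\tau$ is a grafting stage. Here $F\seq M$, so $E\st R'$ by Lemma \ref{lem:more}(b). Hence $R=R'\oplus_EF$ is in $\bS$ and strongly extends $R'$. Since $A=A'\oplus_{R'}R$, we have $R\st A$.

\medskip
\noindent\textbf{Case 2:} $A\in\bS_{\tau+1}$ and $\tau$ is a clique stage. Here $v_\tau\in M$. If $e^i\in R$, then $E^i\seq M$, so $E^i\st R'$ by Lemma \ref{lem:more}(b). Thus $R\in\bS$.

We apply Lemma \ref{lem:peel}, always with $Y=A'$. Let $i_1<\dots<i_n$ be such that each $e^{i_k}$ is in $A\setminus M$. We must show that $\{x^{i_1},\dots,x^{i_n}\}$ is symmetric over $R'$ in $A'$. Let $R^k=A'\cap M^{i_k}$. As $M$ is closed, $R'\seq R^1$. By induction and Lemma \ref{lem:more}(b),
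\[
R'\st R^1\st\dots\st R^n\st A'.
\]
By (C3), $x^{i_k}$ is symmetric over $R^k$ in $A'$. By (C2), it is a name over $R^{k+1}$ if $k<n$. Working downwards with Lemma \ref{lem:stack}, we see that $\{x^{i_k},\dots,x^{i_n}\}$ is symmetric over $R^k$ in $A'$ for each $k$. One more application of that lemma, with $t=\es$, takes us from $R^1$ to $R'$.

\medskip
\noindent\textbf{Case 3:} $A\in\bS_\tau$ and $\tau$ is a limit. By induction $R\in\bS_\tau$. We again apply Lemma \ref{lem:peel}. Given a finite set $a$ of $R$-exits, choose $\si<\tau$ with $a\seq A\res\si$. Let $Y$ be the initial subframe of $A$ determined by the coordinates which are not equal to or above any $v_\rho\in A$ with $\rho\geq\si$. Since $v_\rho$ is maximal in $A\res(\rho+1)$, we have $A\res\si\seq Y$. Thus $a\setminus Y=\es$, and it suffices to show that $Q\st Y$, where $Q=R\cap Y$.

For $\si\leq\rho\leq\tau$ let
\[
B^\rho=(Y\res\rho)\oplus_{Q\res\rho}Q.
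\]
For $\rho<\tau$, the frame $R\res\rho$ is strongly extended by both $A\res\rho$ and $R$. By Lemma \ref{lem:more}(c), $Q\res\rho$ is strongly extended by both $Y\res\rho$ and $Q$. Hence $Y\res\rho\st B^\rho$ and $Q\st B^\rho$.

We claim that $B^\rho\st B^{\rho+1}$. If $Y$ misses the block at $\rho$, the two frames are equal. Otherwise $\rho$ is a grafting stage, and by (F2),
\[
Y\res(\rho+1)=(Y\res\rho)\oplus_{E\cap Y}(F\cap Y).
\]
So the order of $B^{\rho+1}$ is generated by those of $B^\rho$ and $F\cap Y$. If $F\seq M$, then $F\cap Y$ is a subframe of $Q$, and again $B^{\rho+1}=B^\rho$. If not, then $M$ misses $F\setminus E$, and $B^{\rho+1}=B^\rho\oplus_{E\cap Y}(F\cap Y)$. By Lemma \ref{lem:more}(c), $E\cap Y\st F\cap Y$ and $E\cap Y\st Y\res\rho\st B^\rho$. The claim follows.

The sequence of frames $B^\rho$ is continuous at limits. By Lemma \ref{lem:more}(a), we conclude that $Q\st B^\si\st B^\tau=Y$.
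\end{proof}

\begin{corollary}\label{cor:cc}
$\bS$ is $\aleph_2$-c.c.
\end{corollary}
\begin{proof}
Given $\aleph_2$ conditions, we may assume by the $\ch$ that they form a $\Delta$-system and induce the same order on its root $R$. Let $M\supseteq R$ be closed. All but $\aleph_1$ of the conditions meet $M$ exactly in $R$. Any two of these are compatible, by Proposition \ref{prop:root} and Lemma \ref{lem:S}(c).
\end{proof}

\section{Finding Symmetric Names}

We now study the extension by $\bS$, under the following assumption. It will be secured by bookkeeping in Section 6.

\begin{assumption}\label{ass}
For every $E\in\bS$ and every strong extension $F$ of $E$, there are $\aleph_3$ grafting stages which use $E$ and a copy of $F$ over $E$.
\end{assumption}

Each of these copies is itself a member of $\bS$, and any two of them meet in $E$.

\subsection{The Generic Frame}

Let $H$ be generic for $\bS$. Let $W=\bigcup H$, an uncountable frame, and let $\ps=\ps(W)$. By countable closure, every countable subset of $W$ in $V[H]$ belongs to $V$ and is contained in a member of $H$.

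\begin{lemma}\label{lem:pairs}
For $D\in H$ and $q\in\ps$, there is a $D$-pair of conditions in $\ps$ which both include $q$.
\end{lemma}
\begin{proof}
Let $B\in\bS$ be any strong extension of $D$ with $q\in\ps(B)$. By Proposition \ref{prop:basic}(b), $(q,\es)$ splits over $D$ in $B$, say with frames $C^0$ and $C^1$. By Assumption \ref{ass}, some copy of $C^0\oplus_BC^1$ over $B$ is in $\bS$. This copy extends $B$ and contains the required pair. The lemma follows by density.
\end{proof}

\begin{lemma}\label{lem:ccc}
$\ps$ is c.c.c.\ in $V[H]$.
\end{lemma}
\begin{proof}
Suppose that some condition forces $\dot I$ to be an uncountable antichain. Let $N$ be a countable elementary submodel of a large $H(\theta)$ containing this condition, $\dot I$, and $\bS$. Below the condition, build an $\om$-sequence in $\bS\cap N$ which is generic over $N$, and let $A\in\bS$ be its union. Take $H$ with $A\in H$, and let $I=\dot I[H]$. Then $N[H]$ is a countable elementary submodel of $H(\theta)[H]$, and $N[H]\cap W=A$.

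Choose $q\in I\setminus N[H]$ and an $A$-pair $(r^0,r^1)$ as in Lemma \ref{lem:pairs}. Let $a=r^0\cap A=r^1\cap A$. For each $A$-exit $e\in r^0$, choose a finite $d_e\seq e[r^0]$ such that $d_e\sim f[r^1]$ for all $f\in r^1\setminus a$ with $c(f)=c(e)$. The finite set $\Theta$ of all these pairs $(c(e),d_e)$ belongs to $N[H]$, as does $a$. By elementarity, there are $q'\in I$ and $r'\in\ps$, both in $N[H]$, such that $q'\cup a\seq r'$ and
\[
d\sim f[r']\quad\text{whenever }f\in r'\setminus a\text{ and }(c(f),d)\in\Theta.
\]

Suppose that $e\in r^0\setminus r'$ and $f\in r'\setminus r^0$ have the same coordinate. Since $a\seq r'\seq A$, the candidate $e$ is an $A$-exit. Also $f\notin a$. Thus $e[r^0]\sim f[r']$. It follows that $r^0\cup r'$ is a condition which includes the distinct members $q$ and $q'$ of $I$, a contradiction.
\end{proof}

Therefore $\bS*\dot\ps$ is $\aleph_2$-c.c.\ and preserves all cardinals. We work with its dense set of pairs $(A,q)$ such that $q\in\ps(A)$. If $G$ is generic for $\ps$ over $V[H]$, we write $x[G]$ for $x[\bigcup G]$. By Lemma \ref{lem:ccc}, every subset of $\om\times2$ in $V[H][G]$ equals $x[G]$ for some name $x\in V$ over a member of $H$.

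\subsection{Independent Families from Failures of Symmetry}

Splitting is witnessed by a finite amount of information, which we now record.

\begin{definition}
Let $D$ be a frame. A \emph{$D$-type} is a triple $(a,\Theta,b)$ of finite sets, where $a$ is a set of candidates of $D$, $b\seq\om\times2$, and $\Theta$ consists of pairs $(v,d)$ with $v$ a coordinate of $D$ and $d$ a finite subset of $\om\times2$.

Let $r$ be a condition and $x$ a name, both over a frame which has $D$ as a subframe. The pair $(r,x)$ \emph{realizes} $(a,\Theta,b)$ if $r\cap D=a$, $b\seq x[r]$, and for every $D$-exit $e\in r$ there is $d\seq e[r]$ with $(c(e),d)\in\Theta$.

Two types $(a,\Theta,b)$ and $(a',\Theta',b')$ are \emph{adjacent} if $a=a'$, $b\sim b'$, and $d\sim d'$ whenever $(v,d)\in\Theta$ and $(v,d')\in\Theta'$. A set of types is \emph{discrete} if no two of its members, equal or not, are adjacent.
\end{definition}

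Since $\sim$ is witnessed by finite sets, we have the following equivalence.
\begin{enumerate}
\item[$(\dagger)$] $(r^0,x^0)$ and $(r^1,x^1)$ realize some pair of adjacent $D$-types iff $(r^0,r^1)$ is a $D$-pair and $x^0[r^0]\sim x^1[r^1]$.
\end{enumerate}
There are countably many $D$-types, so $V$ contains at most $\aleph_1$ discrete sets of them.

Let $D\in H$, and let $\Sigma\in V$ be a discrete set of $D$-types. In $V[H][G]$, let $\cY(D,\Sigma)$ consist of all $x[G]$, where $x\in V$ is a name over $W$ for which some $q\in G$ has the following property: every $D$-type realized by a pair $(r,x)$ with $q\seq r\in\ps$ belongs to $\Sigma$.

\begin{lemma}\label{lem:indep}
$\cY(D,\Sigma)$ is independent.
\end{lemma}
\begin{proof}
Suppose that $x^0[G]\sim x^1[G]$, where $q^i\in G$ has the above property for $x^i$. Choose $r\in G$ with $q^0\cup q^1\seq r$ and $x^0[r]\sim x^1[r]$. By Lemma \ref{lem:pairs}, there is a $D$-pair $(r^0,r^1)$ of conditions in $\ps$ which include $r$. By $(\dagger)$, the pairs $(r^0,x^0)$ and $(r^1,x^1)$ realize adjacent types. Both types are in $\Sigma$, a contradiction.
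\end{proof}

\begin{proposition}\label{prop:names}
Suppose that $(A^*,q^*)$ forces that $\dot\cX\seq\mathcal P(\om\times2)$ is not a union of $\aleph_1$ independent families. Let $\cN$ be the set of pairs $(E,x)$ such that $x$ is a name over $E$ and $(E,p_x)$ is a condition below $(A^*,q^*)$ which forces $x[\dot G]\in\dot\cX$.

Then for every closed $M$ there is $(E,x)\in\cN$ such that $x$ is symmetric over $A\cap M$ in $A$ whenever $E\st A\in\bS$.
\end{proposition}
\begin{proof}
By the $\ch$, there are at most $\aleph_1$ frames $R\in\bS$ contained in $M$, and each has $\aleph_1$ strong extensions up to isomorphism over $R$. For each such $R$ and each isomorphism class, use Assumption \ref{ass} to choose $\aleph_1$ grafting stages which use $R$ and a member of that class. Let $\cD\seq\bS$ be the set of all the extensions used at these stages. Then $|\cD|\leq\aleph_1$.

By Lemma \ref{lem:indep}, $(A^*,q^*)$ forces that some member of $\dot\cX$ lies outside all the families $\cY(D,\Sigma)$ with $D\in\cD\cap\dot H$. Choose $(E,x)\in\cN$ such that $(E,p_x)$ forces $x[\dot G]$ to be such a member.

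Let $E\st A\in\bS$, and let $R=A\cap M$. By Proposition \ref{prop:root}, $R\in\bS$ and $R\st A$. Suppose that $x$ is not symmetric over $R$ in $A$. Fix $D$, $C$, and $q$ such that $R\st D$, $A\oplus_RD\st C$, and $p_x\seq q\in\ps(C)$, but $(q,\{x\})$ does not split over $D$ in $C$.

We graft this counterexample into $\bS$. Since $A$ meets only countably many blocks, $\cD$ contains a copy of $D$ over $R$ which meets $A$ in $R$. So we may assume that $D\in\cD$ and $A\cap D=R$. By Lemma \ref{lem:S}(c), $A\oplus_RD\in\bS$. By Assumption \ref{ass}, we may then assume that $C\in\bS$. Both replacements are by isomorphisms over $A$, so they fix $x$ and preserve the failure of splitting.

Let $\Sigma$ be the set of $D$-types realized by pairs $(r,x)$, where $q\seq r\in\ps(K)$ for some strong extension $K$ of $C$. By $(\dagger)$ and the failure of splitting, $\Sigma$ is discrete. Take a generic $H*G$ containing $(C,q)$, which is a condition below $(E,p_x)$. As $D\st C$, we have $D\in H$. Every condition in $\ps$ lies in $\ps(K)$ for some $K\in H$ with $C\st K$. Hence $q$ witnesses that $x[G]\in\cY(D,\Sigma)$. This contradicts the choice of $(E,x)$.
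\end{proof}

\section{Constructing the Model over $L$}

Assume that $V=L$. We use only the $\gch$ and diamond on the set $T=\{\tau<\om_3:\operatorname{cf}(\tau)=\om_2\}$. Fix a sequence $\langle\cN_\tau:\tau\in T\rangle$ such that for every $\cN\seq L_{\om_3}$ there are stationarily many $\tau\in T$ with $\cN\cap L_\tau=\cN_\tau$. Also fix a list, indexed by $\om_3\setminus T$, in which every pair of frames in $L_{\om_3}$ appears $\aleph_3$ times.

We now make the choices left open in Section 4. Suppose that $\tau\notin T$ and that $(E,F)$ is the pair listed at $\tau$. If $E\in\bS_\tau$ and $E\st F$, we make $\tau$ a grafting stage, using $E$ and a copy of $F$ over $E$. Suppose that $\tau\in T$. If there are $\be$ and $\langle M^i,E^i,x^i:i<\om_2\rangle$ which satisfy (C1)--(C3), with every $(E^i,x^i)$ in $\cN_\tau$, we make $\tau$ a clique stage using such objects. All other stages are trivial. Each member of $\bS$ is in some $\bS_\tau$ with $\tau<\om_3$, so Assumption \ref{ass} holds.

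\begin{proof}[Proof of Theorem \ref{thm:main}]
We force with $\bS*\dot\ps$, which preserves cardinals.

We first compute the continuum. In $V[H]$ we have $\aleph_3^{\aleph_0}=\aleph_3$, and $\ps$ is c.c.c.\ of size at most $\aleph_3$. So $2^{\aleph_0}\leq\aleph_3$ in $V[H][G]$. For the reverse inequality, let $F$ be the frame with coordinates $u_n$ of rank $0$, for $n<\om$, and two candidates $f_n,g_n$ at each $u_n$, both with name $(\es,\es)$. No condition contains both $f_n$ and $g_n$. By Assumption \ref{ass} with $E=\es$, and by density, $W$ includes $\aleph_3$ disjoint copies of $F$. Each copy gives a real $\{n:f_n\in\bigcup G\}$. Given two copies and a condition in $\ps$, choose $n$ such that the condition has no candidate at either copy of $u_n$. We may add $f_n$ from the first copy and $g_n$ from the second. So these reals are distinct, and $2^{\aleph_0}=\aleph_3$.

Next we verify the hypothesis of Lemma \ref{lem:universal}. Suppose that $(A^*,q^*)$ forces that $\dot\cX$ is loopless, is not a union of $\aleph_1$ independent families, and has no clique of size $\aleph_2$. Let $\cN$ be as in Proposition \ref{prop:names}, and for each closed $M$ choose $(E_M,x_M)\in\cN$ as given there. For $\si<\om_3$, the set $U_\si$ has at most $\aleph_2^{\aleph_1}=\aleph_2$ closed subsets. For $\tau\in T$, every closed subset of $U_\tau$ is contained in some earlier $U_\si$. Hence we can find $\tau\in T$ such that $\cN\cap L_\tau=\cN_\tau$, and such that $E_M\in\bS_\tau$ and $(E_M,x_M)\in L_\tau$ for every closed $M\seq U_\tau$.

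Using Lemma \ref{lem:closure} and an enumeration of $U_\tau$, recursively choose closed sets $M^i$, for $i<\om_2$, which increase to $U_\tau$ and satisfy $E_{M^i}\seq M^{i+1}$. Pass to a cofinal subsequence on which the height of $E_{M^i}$ is constant. The sets $M^i$ and the pairs $(E_{M^i},x_{M^i})\in\cN_\tau$ then satisfy (C1)--(C3). Therefore $\tau$ is a clique stage.

Let $\langle M^i,E^i,x^i:i<\om_2\rangle$ now denote the sequence actually used at $\tau$, so that each $(E^i,x^i)$ is in $\cN$. Let $A^i$ be the frame $E^i\cup\{v_\tau,e^i\}$, with $v_\tau$ above all coordinates of $E^i$, and let $q^i=p_{x^i}\cup\{e^i\}$. Then $(A^i,q^i)$ is a condition below $(E^i,p_{x^i})$, and hence below $(A^*,q^*)$. There is a generic $H*G$ for which
\[
J=\{i<\om_2:(A^i,q^i)\in H*G\}
\]
is unbounded. Otherwise the $\aleph_2$-c.c.\ would give one $j<\om_2$ which is forced to lie above all members of $J$, whereas $(A^j,q^j)$ forces that $j\in J$.

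This generic contains $(A^*,q^*)$. Let $\cX$ be the interpretation of $\dot\cX$. For $i\in J$ we have $x^i[G]\in\cX$. If $i,j\in J$ are distinct, some condition in $G$ contains both $e^i$ and $e^j$, and so $x^i[G]\sim x^j[G]$. Since $\cX$ is loopless, these two sets are distinct. Thus $\{x^i[G]:i\in J\}$ is a clique of size $\aleph_2$ in $\cX$, a contradiction.

So $\oca_T^{\aleph_2}$ holds. Finally, if a space of size $\aleph_2$ is covered by $\aleph_1$ independent sets, then one of them has size $\aleph_2$. Hence $\oca'_{\aleph_2}$ holds as well.
\end{proof}

\begin{remark}
The proof uses $|U_\tau|\leq\aleph_2$ in (C1), and so it gives only the least possible value of the continuum. It does not address Martin's Axiom, or homogeneous sets of size greater than $\aleph_2$.
\end{remark}

\end{document}
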